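# Semi-algebraic varieties with finite-volume quotients are Hermitian symmetric

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathbf D$ be a period domain of polarized Hodge structures on $(V,Q)$, and let $G=\mathrm{Aut}(V_{\mathbb R},Q)$. Let $Z\subset \mathbf D$ be a closed irreducible horizontal subvariety, with stabilizer $\Gamma$ in $G(\mathbb Z)$. Friedman and Laza [FL] proved that $Z$ is an equivariantly embedded Hermitian symmetric domain if $Z$ is semi-algebraic and $\Gamma'\backslash Z$ is quasi-projective for every finite-index subgroup $\Gamma'\subset\Gamma$. At the end of their Section 1 they ask two questions. Is it enough that $\Gamma\backslash Z$ be quasi-projective? Is it enough that it have finite volume?

**Previous results.** Ullmo and Yafaev [UY] independently treated Shimura varieties. Arithmeticity was removed for ball quotients by Baldi and Ullmo [BU], and for Hermitian $\mathbf D$ and compact $\Gamma\backslash Z$ by Chan and Mok [CM, Theorem 5.22].

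Kollár and Pardon [KP] posed an intrinsic problem, in which $\Gamma$ is any discrete group of biholomorphisms. It was recently solved for compact quotients [O1, O2]. In particular, a bounded semi-algebraic domain in an affine variety with a compact quotient is symmetric [O2].

For finite-volume quotients of bounded pseudoconvex domains, symmetry is known when the boundary is $C^2$ (Zimmer) or piecewise $C^2$ with transverse faces (Pu–Wang), and when the domain is convex (Kuai–Liu–Wu). See [PW] for all three. A semi-algebraic domain need not satisfy any of these conditions.

**New results.** The first theorem answers both questions of Friedman and Laza. It also removes arithmeticity and weakens semi-algebraicity.

**Theorem A.** *Let $Z\subset\mathbf D$ be a closed irreducible horizontal analytic subvariety that is definable in some o-minimal expansion of the real field, for example semi-algebraic. Let $\Gamma\subset G$ be any discrete subgroup preserving $Z$. Suppose that either*

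*(a) $\Gamma\backslash Z$ has finite volume for the Hodge metric, or*

*(b) $\Gamma\backslash Z$ is quasi-projective.*

*Then $Z$ is an equivariantly embedded Hermitian symmetric domain. It is an orbit of a connected semisimple subgroup of $G$ normalized by the Hodge circles of the points of $Z$.*

The second theorem no longer assumes that $\Gamma$ acts on an ambient space. It passes from the compact quotients of [O2] to quasi-projective and finite-volume quotients.

**Theorem B.** *Let $U$ be a nonempty, connected, bounded, semi-algebraic open subset of an irreducible complex affine variety $\mathcal V$. Let $\Gamma$ be any group of biholomorphisms of $U$ acting properly discontinuously. Suppose that either*

*(a) $U$ is Stein and $\Gamma\backslash U_{\rm reg}$ has finite Bergman or finite Kobayashi–Eisenman volume, or*

*(b) $\Gamma\backslash U$ is quasi-projective and $U\to\Gamma\backslash U$ is unramified over a dense Zariski open set (for example, $\Gamma$ acts freely).*

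*Then $U$ is smooth and biholomorphic to a bounded symmetric domain.*

The Bergman volume is that of the Bergman metric, defined by the $L^2$ holomorphic top forms on $U_{\rm reg}$. This metric is positive definite because polynomial forms are $L^2$. The Kobayashi–Eisenman density at $x$ is $\inf|\det f'(0)|^{-2}$, taken over holomorphic maps $f$ from the unit ball to $U_{\rm reg}$ with $f(0)=x$.

If $\mathbf D$ is Hermitian, the varieties $Z$ of [FL] are bounded and Stein in the Harish-Chandra realization. So Theorem B applies to them, with arbitrary groups of biholomorphisms of $Z$. For non-Hermitian $\mathbf D$, I prove this intrinsic statement only when $Z$ has a bounded semi-algebraic realization.

**Corollary.** *The Teichmüller space of genus $g\ge2$ is not biholomorphic to any bounded semi-algebraic domain.*

Indeed, it covers a quasi-projective variety and has discrete automorphism group [Ro].

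**Methods and credit.** Theorem A rests on a version of the theorem of the fixed part (compare [Sc]) that needs no compactification.

Theorem B uses scaling, as in the work of Rosay, Pinchuk and Frankel [Fr]. Peak points on a generic boundary stratum, analytic discs and a quadratic model all appear in [O2]. There, cocompactness supplies orbit points at which to rescale. The main new step here is to find such points without cocompactness. We show that the model is convex and approximates $U$ with a power saving. This traps an open set of Bergman geodesics in the region where the approximation holds, and Poincaré recurrence then gives the orbit points. The final step is Vey's Lie algebra argument [Ve], also used for lattices in [PW].

## 2. Proof of Theorem A

A *tensor* means an element of a finite sum of tensor spaces of $V_{\mathbb C}$. Each $z\in\mathbf D$ gives a circle $h_z:U(1)\to G$, and a Hodge decomposition and Hodge norm on tensors. For $z\in Z_{\rm reg}$ we have $T_zZ\subset\mathfrak g_z^{-1,1}$, and the adjoint of $\theta\in T_zZ$ is $\bar\theta$.

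Over $Z_{\rm reg}$ the flat connection is $\nabla+\theta+\bar\theta$. Here $\nabla$ is unitary and preserves the Hodge decomposition, and the Higgs field $\theta$ is holomorphic. The Hodge metric is Kähler on $Z_{\rm reg}$.

**Lemma 2.1.** *If a tensor $v$ spans a $\Gamma$-stable line, then $\theta v=\bar\theta v=0$ for all $z\in Z_{\rm reg}$ and $\theta\in T_zZ$.*

*Proof.* On a holomorphic disc in $Z_{\rm reg}$ with tangent vector $\theta$, put $f=\|v\|^2$ and $\mathcal E=\|\theta v\|^2+\|\bar\theta v\|^2$. Since $\nabla'v=-\theta v$ and $\nabla''v=-\bar\theta v$,
$$\partial f=-2\langle\theta v,v\rangle,\qquad \partial\bar\partial f=2\mathcal E .$$
Decompose $v=\sum v_p$ by the first Hodge index, and put $t_p=\|v_p\|$. Then
$$|\langle\theta v_p,v_{p-1}\rangle|^2\le t_pt_{p-1}\|\theta v_p\|\,\|\bar\theta v_{p-1}\|.$$
The indices range over a fixed finite set, so $\sum t_pt_{p-1}\le\kappa\sum t_p^2$ for a constant $\kappa<1$. Cauchy–Schwarz gives $|\partial f|^2\le2\kappa f\mathcal E$. Hence $u=\log f$ satisfies
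$$\partial\bar\partial u\ \ge\ 2(1-\kappa)\mathcal E/f\ \ge\ (1-\kappa)|\partial u|^2. \tag{2.1}$$

Remove from $Z$ its singular locus and the fixed loci of the elements of $\Gamma$ that act nontrivially. Let $Y$ be the quotient of what remains. Give $Y$ the Hodge metric in case (a) and a Fubini–Study metric in case (b). Both are Kähler. Since $\Gamma$ changes $u$ by constants, $du$ descends to $Y$, and (2.1) gives $\Delta u\ge(1-\kappa)|du|^2$. Integration by parts gives, for every compactly supported Lipschitz function $\eta$ on $Y$,
$$\int_Y\eta^2|du|^2\le\frac4{(1-\kappa)^2}\int_Y|d\eta|^2 .$$

We can take $\eta=1$ on any given compact set and make the right side arbitrarily small. To see this, recall that nowhere dense analytic subsets have zero capacity: near $\{\phi=0\}$, the function $\log\log(1/|\phi|)$ has finite Dirichlet integral.

First choose $\eta$ with compact support in $\Gamma\backslash Z$. In case (a), take a slowly decreasing function of the distance to a point in the complete space $\Gamma\backslash\mathbf D$. In case (b), use that the boundary in a projective closure has zero capacity. Then cut $\eta$ off near the analytic set that was removed, using zero capacity again.

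So $du=0$, and (2.1) gives $\mathcal E=0$. ∎

Let $\mathcal I$ be the set of tensors killed by all such $\theta$ and $\bar\theta$. Let $\mathfrak m\subset\mathfrak g=\operatorname{Lie}G$ be its annihilator.

A tensor in $\mathcal I$ is $\nabla$-parallel. Its Hodge components are therefore $\nabla$-parallel, and by type they are killed by $\theta$ and $\bar\theta$. So they are constant on the connected manifold $Z_{\rm reg}$, and they lie in $\mathcal I$. Hence $h_z$ normalizes $\mathfrak m$. In particular $\mathfrak m$ is stable under the Cartan involution $\operatorname{Ad}h_z(i)$, so it is reductive. Put $\mathfrak l=[\mathfrak m,\mathfrak m]$.

Each $\theta\in T_zZ$ lies in $\mathfrak m_{\mathbb C}$. Its central component has type $(-1,1)$, so is nilpotent. That component also commutes with its adjoint, so it vanishes. Thus $T_zZ\subset\mathfrak l_{\mathbb C}$.

The stabilizer $H$ of $Z$ in $G$ is closed and definable, so it has finitely many components. Its Zariski closure $\mathbf H$ is the stabilizer of a line of tensors [Bo, 5.1]. Lemma 2.1 gives $\mathfrak m\subset\operatorname{Lie}\mathbf H$. Since $H$ has finitely many components, $\operatorname{Lie}\mathbf H$ is the algebraic hull of $\operatorname{Lie}H$, and the two have the same derived algebra [Bo, 7.9]. So $\mathfrak l\subset\operatorname{Lie}H$.

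The connected group $L$ with Lie algebra $\mathfrak l$ therefore preserves $Z$. Its orbits in $Z_{\rm reg}$ are open, so $Z_{\rm reg}$ is one orbit. This orbit is closed, because the semisimple group $L$ is closed in $G$ and $G$ acts properly. Hence $Z=L\cdot z$.

Horizontality forces $\mathfrak l_{\mathbb C}=\mathfrak l^{-1,1}\oplus\mathfrak l^{0,0}\oplus\mathfrak l^{1,-1}$. So the isotropy algebra is the fixed algebra of a Cartan involution. Thus $Z$ is a symmetric space of noncompact type with an invariant complex structure. This proves Theorem A. ∎

If $\Gamma\subset G(\mathbb Q)$, let $\mathbf M$ be the derived group of the identity component of its Zariski closure. The same argument gives $\mathfrak l\subset\operatorname{Lie}\mathbf M(\mathbb R)\subset\operatorname{Lie}H$. So $Z$ is an orbit of $\mathbf M(\mathbb R)^0$ with $\mathbf M$ defined over $\mathbb Q$, as in [FL].

## 3. A convex model at the boundary of $U$

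The rest of the paper proves Theorem B. Let $n=\dim\mathcal V\ge1$. The letters $A$ and $c$ denote large and small positive constants, which may change from line to line. We write $B_s$ for the open ball of radius $s$ about $0$, and "psh" for plurisubharmonic.

Besides standard semi-algebraic geometry [BCR], we use two results.

* **(F1)** In a semi-algebraic family of connected subsets of a ball, any two points of a member are joined within it by a path of uniformly bounded length [YC, Chapter 4].
* **(F2)** A closed ball has a Lipschitz stratification compatible with finitely many given compact semi-algebraic subsets. A Lipschitz vector field on a skeleton that is tangent to the strata extends to such a field on the ball [Pa]. By uniqueness of integral curves, its flow preserves the strata.

A real submanifold $M\subset\mathcal V_{\rm reg}$ is *generic* if $TM+iTM=T\mathcal V$. It then lies in no proper complex analytic subset. A connected Zariski dense Nash submanifold is generic on a dense open set. Otherwise the complexification of a local Nash parametrization would be an algebraic map of rank less than $n$, and $M$ would lie in a proper subvariety.

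**Lemma 3.1.** *There is a nonempty affine Zariski open set $\mathcal V^\circ\subset\mathcal V_{\rm reg}$ such that $U\cap\mathcal V^\circ$ is Stein. In case (b), $\Gamma\backslash U_{\rm reg}$ has finite Kobayashi–Eisenman volume.*

*Proof.* Stratify $\mathcal V\setminus U$ by connected Nash manifolds, compatibly with $\mathcal V_{\rm sing}$. Choose a polynomial $P\not\equiv0$ on $\mathcal V$ that vanishes on $\mathcal V_{\rm sing}$ and on every stratum that is not Zariski dense. Put $\mathcal V^\circ=\{P\ne0\}$. In case (a), $U\cap\mathcal V^\circ$ is Stein.

In case (b), let $X=\Gamma\backslash U$, with projective closure $\bar X$. By [DG], it suffices to show that an embedded polydisc $D\subset\mathcal V^\circ$ lies in $U$ whenever a Hartogs figure of $D$ does.

By Levi's extension theorem, the quotient map extends from the figure to a meromorphic map $D\dashrightarrow\bar X$. Outside a proper analytic set $E\subset D$, this map is holomorphic with values in $X$. Follow a path in $D\setminus E$ that starts in the figure. At a first exit time from $U$, its image would converge in $X$. By proper discontinuity the path would then converge in $U$, which is absurd. So $D\setminus U\subset E$. But if $D\setminus U$ were nonempty, it would contain a generic piece of a stratum. Hence $D\subset U$.

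Finally, take a smooth dense Zariski open set $X^\circ\subset X$ over which the quotient map is a covering, and a normal crossings compactification of $X^\circ$. The Kobayashi–Eisenman volume is preserved by coverings and decreased by inclusions. Near the boundary of $X^\circ$ it is therefore bounded by a multiple of the Poincaré volume of a punctured polydisc, which is integrable there. ∎

### The edge

Let $S$ be the set of $p\in\bar U\cap\mathcal V^\circ$ at which some strictly psh real quadratic polynomial on the ambient affine space has a strict local maximum on $\bar U$. This is a semi-algebraic subset of $\partial U$.

If any smooth strictly psh function near $p$ in $\mathcal V^\circ$ has a local maximum on $\bar U$ at $p$, then $p\in S$. Indeed, extend it to a strictly psh ambient function, take its quadratic Taylor polynomial, and subtract a small multiple of $|x-p|^2$.

For any polynomial $R\not\equiv0$ on $\mathcal V$, the maximum of $\log|PR|+|x|^2$ on $\bar U$ is thus attained at a point of $S$ where $R\neq0$. So $S$ is Zariski dense. In a Nash stratification of $S$, the strata that are open in $S$ have dense union, so one of them is Zariski dense. We obtain a generic Nash manifold $M$ that is **open in $S$**. We will shrink $M$ several times to nonempty relatively compact open subsets.

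A linear projection gives local coordinates $(z,w)\in\mathbb C^m\times\mathbb C^k$, with $m+k=n$ and $k\ge1$, in which
$$M=\{\operatorname{Im}w=h(z,\operatorname{Re}w)\}$$
and $dh$ is small. Put $y=\operatorname{Im}w-h(z,\operatorname{Re}w)$ and $r=|y|$. Let $\pi(x)\in M$ be the point with the same $(z,\operatorname{Re}w)$ as $x$. We use $(\pi,y)$ as real coordinates.

By Hardt's triviality theorem, we can shrink $M$ to a ball and choose $r_0$ so that
$$(\pi,r):U\cap\{\pi\in M,\ r<r_0\}\to M\times(0,r_0)$$
is a trivial fibration. Fix a component $U'$ of its total space, and keep it when $M$ is shrunk further. Let $F_p\subset\mathbb R^k$ be the fibre of $U'$ over $p\in M$. For $0<s\le r_0$, the set $F_p\cap B_s$ is nonempty and connected, and it does not contain $0$.

Apply (F2) to the complement of $U$ and to $\{y=0\}$. After shrinking, $M$ is open in a stratum. Its coordinate vector fields extend to Lipschitz fields tangent to all strata. Taking combinations with Lipschitz coefficients, we get fields
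$$\xi_i=\partial/\partial\pi_i+a_i(\pi,y)\cdot\partial/\partial y,\qquad a_i\text{ Lipschitz},\quad a_i(\pi,0)=0,$$
whose linear combinations have local flows preserving $U'$.

For $x$ near $p\in M$, flow $x$ for time one along $\sum_i(p_i-\pi_i(x))\xi_i$. Let $Y_p(x)$ be the $y$-coordinate of the endpoint, which lies over $p$. Gronwall's inequality gives, uniformly in $p$,
$$x\in U'\iff Y_p(x)\in F_p,\qquad |Y_p-y|\le A|x-p|\,r,\qquad \operatorname{Lip}\big((Y_p-y)|_{B(p,t)}\big)\le At. \tag{3.1}$$

The quadratic Taylor polynomial of $y$ at $p$ is the sum of a Hermitian form and $\operatorname{Im}w_p$, where $w_p$ is a holomorphic polynomial map vanishing at $p$. The maps $\kappa_p=(z-z(p),w_p)$ are charts of uniform size. When working in $\kappa_p$ we again call the coordinates $(z,w)$, and we put
$$N=|z|^2+|w|,\qquad Q_s=\{N<s\}.$$
There is an $\mathbb R^k$-valued Hermitian quadratic form $H_p$ with
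$$y=\operatorname{Im}w-H_p(z)+O(|z||w|+|w|^2+|z|^3),\qquad Y_p=\operatorname{Im}w-H_p(z)+O(N^{3/2}). \tag{3.2}$$

### The fibres are almost convex

The next lemma is a quantitative form of Bochner's tube theorem. The proof uses Bishop's equation for analytic discs.

**Lemma 3.2.** *Fix $p\in M$ and let $s$ be small. Suppose $B(y_1,t)\subset F_p\cap B_s$ and $y_2\in F_p\cap B_s$. Then $F_p$ contains a ball of radius $(\frac12-A\sqrt s)t$ whose centre is within $As^{3/2}$ of $(y_1+y_2)/2$.*

*Proof.* In the chart $\kappa_p$, write $Y_p(0,w)=\operatorname{Im}w+e(w)$. By (3.1), $e(0)=0$ and $e$ is $A\sqrt s$-Lipschitz on $|w|\le\sqrt s$. Extend $e$ from this ball to $\mathbb C^k$ by radial retraction.

Let $\mathcal S$ send a function in $L^2(S^1,\mathbb R^k)$ to the Hardy function with that imaginary part and with real part zero at the origin. It has norm at most $\sqrt2$ and commutes with rotations. By the contraction principle, for each $\sigma\in L^2(S^1,\mathbb R^k)$ the equation
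$$f=\mathcal S(\sigma-e(f))$$
has a unique solution $f_\sigma$. Moreover $f_0=0$ and $\|f_\sigma-f_{\tilde\sigma}\|_2\le2\|\sigma-\tilde\sigma\|_2$. Taking $\tilde\sigma$ to be a rotation of $\sigma$ gives $\|f_\sigma'\|_2\le2\|\sigma'\|_2$ for the angular derivatives.

Call a Lipschitz loop $\sigma$ in $F_p\cap B_s$ *admissible* if $\|\sigma'\|_2\le A_1s^{3/4}$, where $A_1$ is a fixed large constant. For such a loop, $f_\sigma$ is continuous on the closed disc and $\|f_\sigma\|_\infty\le As^{3/4}<\sqrt s$. So $Y_p(0,f_\sigma)=\sigma$ on the circle, and the disc $(0,f_\sigma)$ has boundary in $U'$.

These discs are equicontinuous, so they depend continuously on $\sigma$ in the uniform norm. Constant loops give constant discs. By Lemma 3.1, $U'$ is pseudoconvex near $p$. So if $\sigma$ contracts through admissible loops, the continuity principle puts the whole disc in $U'$. Evaluating $Y_p$ at its centre gives
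$$\operatorname{mean}(\sigma)+R(\sigma)\in F_p,\qquad R(\sigma)=e(f_\sigma(0))-\operatorname{mean}(e(f_\sigma)).$$
The map $R$ is $A\sqrt s$-Lipschitz on $L^2$, and $R(0)=0$.

By (F1), join $y_1$ to $y_2$ in $F_p\cap B_s$ by a path of length at most $As$. Let $\sigma_0$ equal $y_1$ on the upper half-circle. On the lower half, let it run along the path at constant speed in time $\sqrt s$, rest at $y_2$, and return along the same path in time $\sqrt s$.

Let $\chi$ be the trapezoidal function supported on the upper half-circle that equals $1$ there except on two end arcs of length $\sqrt s$. For $|\eta|<t$, the loop $\sigma_\eta=\sigma_0+\chi\eta$ is admissible. It contracts admissibly: shrink $\eta$ to zero, then retract along the path.

So $F_p$ contains the image of $B_t$ under
$$\eta\mapsto\operatorname{mean}(\sigma_0)+\operatorname{mean}(\chi)\eta+R(\sigma_\eta).$$
This map differs from $\eta\mapsto\eta/2$ by an $A\sqrt s$-Lipschitz map. Its value at $0$ is $(y_1+y_2)/2+O(s^{3/2})$. By the contraction principle its image contains the required ball. ∎

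The functions $\operatorname{dist}(v,s^{-1}F_p)$ and $\operatorname{dist}(v,\mathbb R^k\setminus s^{-1}F_p)$ are semi-algebraic, $1$-Lipschitz in $v$, and at most $|v|$. As $s\to0$ they therefore converge uniformly on bounded sets, with error bounded by a positive power of $s$. The limits are the distance functions of two closed cones. Call the first cone $\hat C_p$ and the complement of the second $C_p$. Then $C_p$ is open and contained in $\hat C_p$.

**Lemma 3.3.** *The cone $C_p$ is nonempty and convex, and its closure is $\hat C_p$.*

*Proof.* Apply Lemma 3.2 with $|y_2|<s^{3/2}$. From a ball of radius $t$ in $F_p\cap B_s$ we get a ball of radius $t'=(\frac12-A\sqrt s)t$ in $F_p\cap B_{s'}$, where $s'=(\frac12+A\sqrt s)s$. Iterate. The scales $s_j$ decrease geometrically, so $\sum\sqrt{s_j}<\infty$ and the ratios $t_j/s_j$ stay bounded below. Hence $C_p\ne\emptyset$.

Rescaling Lemma 3.2 gives $\hat C_p+\hat C_p\subset\hat C_p$ and $C_p+\hat C_p\subset C_p$. So $\hat C_p$ is convex. Any interior point of $\hat C_p$ is the sum of a small element of $C_p$ and an element of $\hat C_p$. Thus $C_p$ is the interior of $\hat C_p$. ∎

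### The model

A *Siegel domain* is a domain $\{\operatorname{Im}w-H(z)\in C\}$, where $C$ is a nonempty open convex cone containing no line, and $H$ is Hermitian with $H(z)\in\bar C\setminus\{0\}$ for $z\ne0$. It is convex and biholomorphic to a bounded domain. Put
$$\Omega_p=\{\operatorname{Im}w-H_p(z)\in C_p\}.$$

**Proposition 3.4.** *After shrinking $M$, there are $\alpha\in(0,\frac14)$, a vector $v_0$, and a basis $\ell_1,\dots,\ell_k$ of $(\mathbb R^k)^*$ such that the following hold in the chart $\kappa_p$, uniformly for $p\in M$.*

1. *$\Omega_p$ is a Siegel domain. Moreover $B(v_0,c)\subset C_p$, $\ell_j(v)\ge c|v|$ on $C_p$, and $\ell_j(H_p(z))\ge c|z|^2$.*
2. *For small $s$, with $\tau_s=(0,is^{1+\alpha}v_0)$,*
$$(\Omega_p+\tau_s)\cap Q_s\ \subset\ U'\cap Q_s\ \subset\ \Omega_p-\tau_s .$$
3. *On each of $U'\cap Q_c$ and $\Omega_p$ there is a holomorphic function $\Theta$ with $c\sqrt N\le\operatorname{Re}\Theta\le|\Theta|\le A\sqrt N$.*

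*Proof.* Fix $p$. Let $\rho$ be strictly psh with a strict local maximum $\rho(p)=0$ on $\bar U$. Take a small closed ball about $p$ in which $S$ coincides with $M$. For all small $\xi\in\mathbb R^k$, the function $\rho+\xi\cdot y$ is strictly psh on this ball. Its maximum over the part of $\bar U$ in the ball is attained away from the boundary sphere. The maximum point lies in $S$, hence in $M$, where $y=0$. So the maximum is $0$. It follows that $\rho\le-c|y|$ on $\bar U$ near $p$.

Since $\rho|_M$ has a maximum at $p$, we have $d\rho_p=-\ell\circ dy$ for a linear form $\ell$. Hence $\ell(y)\ge c|y|$ on $F_p$ near $0$.

Next evaluate $\rho\le0$ at the points $(z,\,iH_p(z)+O(|z|^3))$ of $M$. Add the inequalities for $z$ and $iz$, which cancels the pluriharmonic quadratic terms. This shows that $\ell(H_p(z))$ dominates the Levi form of $\rho$ in the direction $(z,0)$. So $\ell\circ H_p$ is positive definite.

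For each $p$ we can thus choose *rational* data $\ell,v_0,c,\alpha$, with $\alpha<\frac14$, such that:

* $B(v_0,c)\subset C_p$, $\ \ell(y)\ge c|y|$ on $F_p\cap B_c$, and $\ell(H_p(z))\ge c|z|^2$;
* for $|v|<c$, the distances from $v$ to $F_p$ and to $C_p$ differ by at most $|v|^{1+2\alpha}$, and so do the distances to their complements.

Each choice of data works on a semi-algebraic subset of $M$. Countably many such subsets cover $M$, so one has interior. Shrink $M$ into it, and take a basis $\ell_1,\dots,\ell_k$ close to $\ell$.

Statement (2) now follows from (3.1) and (3.2). All errors on $Q_s$ are $O(s^{1+2\alpha})$, whereas translation by $\tau_s$ gives a margin $cs^{1+\alpha}$.

For (1), it remains to show $H_p(z)\in\bar C_p$. For $v\in C_p$, the discs
$$\zeta\mapsto\big(t\zeta z,\ i(v+t^2H_p(z))\big),\qquad 0\le t\le1,$$
have boundaries in a compact subset of $\Omega_p$. Apply the dilation $(z,w)\mapsto(\sqrt s z,sw)$ with $s$ small. By (2) the boundaries then lie in $U'$, and by the continuity principle so do the discs. Apply (2) to the centres and let $s\to0$. This gives $v+H_p(z)\in\bar C_p$. Now let $v\to0$.

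For (3), note that (3.2) gives, on $U'\cap Q_c$,
$$\operatorname{Im}\ell_j(w)\ge c(|\operatorname{Im}w|+|z|^2)-A_0|w|^2 .$$
Put $\vartheta_j=-i\ell_j(w)+(A_0+1)\sum_l w_l^2$. After decreasing $c$, we have $\operatorname{Re}\vartheta_j\ge c|z|^2+|w|^2$ and $\sum_j|\vartheta_j|\asymp N$ on this set. Take $\Theta=\sum_j\vartheta_j^{1/2}$. On $\Omega_p$, do the same with $\vartheta_j=-i\ell_j(w)$. ∎

## 4. The Bergman metric near the edge

If $K$ is the density of a Bergman kernel on the diagonal and $b=\log K$, we normalize the Bergman metric as $g(X,X)=4\sum b_{j\bar l}X_j\bar X_l$. Put $\nu=m+2k$.

### Siegel domains

On a Siegel domain put $Y=\operatorname{Im}w-H(z)$. The Heisenberg translations
$$(z,w)\mapsto(z+z_0,\ w+u+2iH(z,z_0)+iH(z_0)),\qquad z_0\in\mathbb C^m,\ u\in\mathbb R^k,$$
are transitive on the fibres of $Y$. Invariance under them and under dilations gives $b=\phi(Y)$ with $\phi(tv)=\phi(v)-\nu\log t$. At $(0,iv)$, a vector $X=(\zeta,\xi+i\eta)$ has
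$$g(X,X)=\phi''(\xi,\xi)+\phi''(\eta,\eta)-4\phi'(H(\zeta)).$$
Each of the three terms is nonnegative.

Euler's identity $\phi''(v,\cdot)=-\phi'$ gives $\nabla b=(0,-iY)$. The flow of $\nabla b$ multiplies $Y$ by $e^{-t}$, so it multiplies the three terms by $e^{2t}$, $1$ and $e^t$. Since $2\operatorname{Hess}b$ is the Lie derivative of $g$ along $\nabla b$, we obtain
$$|\nabla b|^2=\nu,\qquad \operatorname{Hess}b\ge0,\qquad g(\nabla\log\ell(Y),\nabla b)=-1 \tag{4.1}$$
for every linear form $\ell$ positive on $C$.

Call a Siegel domain with base point $a=(0,iv)$ *normalized* if both sets
$$\{\xi\in\mathbb R^k:v\pm\xi\in C\},\qquad\{z\in\mathbb C^m:v-H(z)\in C\} \tag{4.2}$$
lie between $B_1$ and $B_{2n}$. By John's ellipsoid theorem, this can be arranged by a real linear change of $w$ and a complex linear change of $z$.

For a normalized domain we have $|v|\le2n$, $B(v,1)\subset C$ and $|H(z)|\asymp|z|^2$. So any sequence of normalized data $(C,H,v)$ has a convergent subsequence. The limit cone contains no line, because the first set in (4.2) stays bounded. Hence the limit defines a Siegel domain. The domains of the subsequence eventually lie in one fixed Siegel domain, defined by $k$ inequalities $\operatorname{Im}\ell'_j(w)>c|z|^2$.

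Consequently all normalized domains contain a ball $B(a,4c_0)$ of fixed radius. On $B(a,3c_0)$ their Bergman kernels and metrics are uniformly bounded above and below. The lower bounds follow by restricting $L^2$ functions from the fixed larger domain.

### Comparison

Put $\epsilon=\alpha/4$ and $d(x)=\operatorname{dist}(y(x),\mathbb R^k\setminus C_{\pi(x)})$. The function $d$ is continuous by (3.1). For small $r_1$, the set
$$W=\{x:\ \pi(x)\in M,\ \ 0<r<r_1,\ \ d>r^{1+\epsilon}\}$$
is an open subset of $U'$.

Let $x\in W$ and $p=\pi(x)$. In the chart $\kappa_p$ we have $x=(0,u+iv)$, with $|u|\le Ar$ and $v=y(x)+O(r^2)$. Choose $T(z,w)=(T_1z,T_2(w-u))$ normalizing $\Omega_p$ at this point. Put $\Psi_x=T\circ\kappa_p$ and $a=\Psi_x(x)$.

By Proposition 3.4(1), before normalization the first set in (4.2) has inradius comparable to $d$ and lies in $B_{Ar}$. The second lies between $B_{c\sqrt d}$ and $B_{A\sqrt r}$. Hence
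$$\|T_1^{-1}\|\le A\sqrt r,\qquad\|T_1\|\le A/\sqrt d,\qquad\|T_2^{-1}\|\le Ar,\qquad\|T_2\|\asymp1/d. \tag{4.3}$$

From now on $g$ is the Bergman metric of $U_{\rm reg}$, and $b=\log K_U$ in the original fixed coordinates near $M$. Put $L=\log\ell_1(y)$, so that $e^L\asymp r$ on $W$.

**Proposition 4.1.** *There is $\beta>0$ such that, for small $r_1$, the following hold at every $x\in W$.*

1. *$|\nabla b|^2=\nu+O(r^\beta)$ and $\operatorname{Hess}b\ge-Ar^\beta g$.*
2. *$|\nabla L|\le A$ and $g(\nabla L,\nabla b)=-1+O(r^\beta)$.*
3. *In the chart $\Psi_x$, the metric $g$ at $x$ is uniformly comparable to the Euclidean metric. In the original coordinates, $g$-unit vectors have length at most $A\sqrt r$.*
4. *$c(r/d)^2\le e^{b+\nu L}\le A(r/d)^\nu$.*

*Proof.* Work in $\kappa_p$, with $s=r^{1-\epsilon}$. In normalized coordinates the translation $\tau_s$ has size at most $As^{1+\alpha}/d\le Ar^\epsilon$. Also $N\le Ar$ on $T^{-1}B(a,4c_0)$. Hence
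$$T^{-1}B(a,3c_0)\subset(\Omega_p+\tau_s)\cap Q_{s/2}\subset U'.$$

Let $(D,D_s)$ be either $(U\cap\mathcal V^\circ,\ U'\cap Q_s)$ or $(\Omega_p+\tau_s,\ (\Omega_p+\tau_s)\cap Q_s)$. In the first case $K_D=K_U$, since $L^2$ holomorphic forms extend across analytic sets. We claim that
$$(1-Ar^{\epsilon/4})K_{D_s}\le K_D\le K_{D_s}\quad\text{on }T^{-1}B(a,2c_0). \tag{4.4}$$

The second inequality is monotonicity. For the first, fix a point $x'$ of this set. Let $f$ be holomorphic on $D_s$, of $L^2$ norm one, with $|f(x')|^2=K_{D_s}(x')$. This value is at least $1$, since $D_s$ has small volume.

Let $\chi$ be a cutoff supported in $Q_s$ and equal to $1$ on $Q_{s/2}$, with $0\le\chi\le1$ and $|d\chi|\le A/s$. Put $\lambda=r^{-1/2+\epsilon/4}$. View $\chi fe^{-\lambda\Theta}$ as a top form on $D$, extended by zero. Its $\bar\partial$ has $L^2$ norm at most
$$\delta=As^{-1}\exp(-cr^{-\epsilon/4}).$$

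The Stein manifold $D$ carries a bounded strictly psh function whose Levi form is uniformly positive on $D_s$. In the first case take the ambient squared norm. In the second take $(1+|z|^2)\sum_j|\ell_j(w)+i|^{-2}$. Hörmander's estimate for $(n,1)$-forms [De, VIII.6] gives a form $f_1$ of norm at most $A\delta$ such that $\chi fe^{-\lambda\Theta}-f_1$ is holomorphic on $D$.

The form $f_1$ is holomorphic on the ball of radius $r^2$ about $x'$, so $|f_1(x')|\le Ar^{-2n}\delta$. Also $|\lambda\Theta(x')|\le Ar^{\epsilon/4}$. Since $\delta$ decays faster than every power of $r$, this proves (4.4).

By (4.4) and Proposition 3.4(2),
$$(1-Ar^{\epsilon/4})K_{\Omega_p-\tau_s}\le K_U\le(1+Ar^{\epsilon/4})K_{\Omega_p+\tau_s}.$$
In normalized coordinates, therefore, $\log K_U-\log K_{T\Omega_p}=O(r^{\epsilon/4})$ on $B(a,2c_0)$. Both kernels are bounded below there. By Cauchy estimates, their derivatives of each order are uniformly bounded. Interpolating between $C^0$ and $C^4$, the difference of the logarithms is $O(r^\beta)$ in $C^3(B(a,c_0))$, with $\beta=\epsilon/16$.

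Returning to the original coordinates changes $\log K_U$ by a constant plus $\log|\det\kappa_p'|^2$. By (4.3), the derivatives of this term in normalized coordinates are $O(\sqrt r)$. So (4.1) and (4.3) give (1) and (3).

At $x$, the function $\ell_1(y)-\ell_1(\operatorname{Im}w-H_p(z))$ is $O(r^2)$, and its differential in normalized coordinates is $O(r^{3/2})$. The function $\ell_1(\operatorname{Im}w-H_p(z))$ is comparable to $r$ and has normalized differential $O(r)$. With (4.1), this gives (2).

Finally $e^{b(x)}\asymp|\det T|^2$. By (4.3) this lies between $cr^{-\nu}(r/d)^2$ and $Ad^{-\nu}$, which is (4). ∎

**Lemma 4.2.** *Let $x_j\in W$ with $r(x_j)\to0$. Suppose that $x_j\to p$ and that the normalized models at $x_j$ converge to a Siegel domain $\Omega$. Let $X$ be a connected reduced complex space. Let $f_j:X\to U$ be holomorphic, with $f_j(q_j)=x_j$ and $q_j\to q\in X$.*

*Then $f_j\to p$ locally uniformly. If $X$ is smooth, a subsequence of $\Psi_{x_j}\circ f_j$ converges locally uniformly to a holomorphic map $X\to\Omega$.*

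*Proof.* We have $p\in\bar M\subset S$. Let $\rho$ be psh with a strict local maximum on $\bar U$ at $p$. The $f_j$ are bounded, so they form a normal family. Any limit $f$ has $f(q)=p$. The maximum principle for $\rho\circ f$ shows that $f^{-1}(p)$ is open. So $f\equiv p$.

Let $X$ be smooth. The image under $f_j$ of any connected relatively compact neighbourhood of $q$ eventually lies in $U'\cap Q_c$, in the chart $\kappa_{\pi(x_j)}$. Apply Harnack's inequality to $\operatorname{Re}\Theta\circ f_j$. It gives $N\circ f_j=O(r(x_j))$ on each compact set.

Now use Proposition 3.4(2) with $s=r(x_j)^{1-\epsilon}$. On each compact set, $\Psi_{x_j}\circ f_j$ eventually takes values in a translate of the normalized model by a vector tending to zero. These translates lie in a fixed translate of a Siegel domain, which is taut, and the images of the $q_j$ converge. So a subsequence converges to a map into $\bar\Omega$. It sends $q$ into $\Omega$. By convexity and the maximum principle, it sends all of $X$ into $\Omega$. ∎

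**Corollary 4.3.** *For small $r_1$, the image of $W$ in $\Gamma\backslash U_{\rm reg}$ has finite $g$-volume.*

*Proof.* By Lemma 3.1, we may assume that the quotient has finite Kobayashi–Eisenman volume. Apply Lemma 4.2 with $X$ the unit ball. It shows that, for small $r_1$, the numbers $|\det(\Psi_x\circ f)'(0)|$ are uniformly bounded over $x\in W$ and holomorphic $f:X\to U$ with $f(0)=x$. By Proposition 4.1(3), the $g$-volume on $W$ is then at most a constant times the Kobayashi–Eisenman volume. ∎

## 5. Trapped geodesics and recurrence

**Proposition 5.1.** *There is a nonempty open set of unit tangent vectors whose geodesics exist for all $t\ge0$, stay in $W$, and satisfy $r\to0$.*

*Proof.* We choose a small $\eta>0$, then decrease $r_1$ so that $r_1^\beta\le\eta$, and then choose a small $r_2>0$. The constants $A$ below do not depend on these choices.

Suppose a unit-speed geodesic $x(t)$ lies in $W$ and satisfies $\dot b>\sqrt\nu-2\eta$. Proposition 4.1(1) gives
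$$\Big|\dot x-\frac{\nabla b}{\sqrt\nu}\Big|^2=1-\frac{2\dot b}{\sqrt\nu}+\frac{|\nabla b|^2}{\nu}\le A\eta .$$
So $\dot b=\sqrt\nu+O(\sqrt\eta)$ and, by Proposition 4.1(2), $\dot L=-1/\sqrt\nu+O(\sqrt\eta)$. Put $\mu=1/(2\sqrt\nu)$. Fix $\eta$ so small that these estimates imply
$$\dot L\le-\mu,\qquad \dot b+\nu\dot L\le2\epsilon\mu. \tag{5.1}$$

Fix $p_0\in M$. Let $x_0$ be the point with $\pi(x_0)=p_0$ and $y(x_0)=r_2v_0$. There $d\asymp r\asymp r_2$. For small $r_2$, all unit vectors near $\nabla b(x_0)/|\nabla b(x_0)|$ are based in $W$ and have $\dot b>\sqrt\nu-\eta$.

Take such an initial vector. Let $[0,t_*)$ be the maximal interval on which its geodesic exists, lies in $W$, and satisfies $\dot b>\sqrt\nu-2\eta$. By (5.1), on this interval
$$r(t)\le Ar_2e^{-\mu t}.$$
Integrating the Hessian bound and the Euclidean speed bound of Proposition 4.1 gives
$$\dot b(t)\ge\sqrt\nu-\eta-Ar_2^\beta,\qquad|x(t)-p_0|\le A\sqrt{r_2}.$$
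Proposition 4.1(4) and (5.1) give
$$r/d\le Ae^{\epsilon\mu t}\le A\,r_2^\epsilon\,r^{-\epsilon}.$$

For small $r_2$ we conclude that, throughout $[0,t_*)$,
$$\dot b\ge\sqrt\nu-\tfrac32\eta,\qquad r\le r_1/2,\qquad d\ge2r^{1+\epsilon},$$
and $\pi(x(t))$ stays in a compact subset of $M$.

Suppose $t_*$ were finite. Then $|\dot L|\le A$ would bound $r$ below, so the geodesic would stay in a compact subset of $W$. It would extend past $t_*$ with all the conditions intact. Hence $t_*=\infty$. ∎

Let $\mathcal O$ be a nonempty relatively compact open set of such vectors. Project its forward orbit under the geodesic flow to the unit tangent bundle of the orbifold $\Gamma\backslash U_{\rm reg}$. By Corollary 4.3, the resulting set has finite Liouville measure. The time-one map sends this set into itself, injectively and preserving measure.

By Poincaré recurrence, some vector of $\mathcal O$ returns to the image of $\mathcal O$ infinitely often. Passing to a subsequence of return times, we obtain $\gamma_j\in\Gamma$ and $q_j\to q\in U$ with
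$$x_j=\gamma_j(q_j)\in W,\qquad r(x_j)\to0. \tag{5.2}$$

## 6. End of the proof of Theorem B

### $U$ is a Siegel domain

Pass to a subsequence of (5.2) to which Lemma 4.2 applies. Then $\gamma_j\to p\in\mathcal V_{\rm reg}$ locally uniformly. Automorphisms preserve singular points, so $U$ is smooth. By the second part of the lemma, we may assume that $\Psi_{x_j}\circ\gamma_j$ converges to a map $f:U\to\Omega$.

By Proposition 3.4(2) and (4.3), the inverse maps $\iota_j=\gamma_j^{-1}\circ\Psi_{x_j}^{-1}$ are eventually defined on each compact subset of $\Omega$. They are bounded, so a subsequence converges to a map $\iota:\Omega\to\bar U$. We have $\iota\circ f=\mathrm{id}$, so $\iota$ has generic rank $n$.

Put $E=\iota^{-1}(\mathcal V_{\rm sing})$, a proper analytic subset of $\Omega$. The maps $\iota_j$ are injective. By Hurwitz's theorem, $\iota$ is locally biholomorphic at each $a\notin E$. So $\iota(a)$ lies in the image of $\iota_j$ for large $j$, and hence in $U$. Passing to the limit gives $f(\iota(a))=a$. Thus $f$ is a biholomorphism from $U$ onto $\Omega\setminus E$.

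Every automorphism of $\Omega\setminus E$ extends holomorphically across $E$. Indeed, $\Omega$ lies in a domain $\{\operatorname{Im}\ell'_j(w)>c|z|^2,\ 1\le j\le k\}$, so Riemann's extension theorem applies first to the $w$-components and then to the $z$-components. By convexity the extension takes values in $\Omega$. The inverse extends too, so the extension is an automorphism of $\Omega$ preserving $E$.

Let $\hat\gamma_j$ be the extension of $f\gamma_jf^{-1}$. The bounded maps $\iota\circ\hat\gamma_j$ converge to $p$ on $\Omega\setminus E$, hence on $\Omega$. They send $E$ into $\mathcal V_{\rm sing}$, which is closed and does not contain $p$. So $E=\emptyset$, and $U\cong\Omega$.

### The automorphism group is unimodular

The Lie group $\mathcal G=\operatorname{Aut}(\Omega)$ acts properly. Let $\mathrm{vol}$ be the invariant volume for which $\Gamma\backslash\Omega$ has finite measure. Choose a Borel set $\mathcal F\subset\Omega$ of finite volume meeting every $\Gamma$-orbit, and a closed ball $K\subset\Omega$. Writing $|\cdot|$ for left Haar measure on $\mathcal G$, Fubini's theorem gives
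$$\int_K|\{\gamma:\gamma x\in\mathcal F\}|\,d\mathrm{vol}(x)=\int_{\mathcal F}|\{\gamma:x\in\gamma K\}|\,d\mathrm{vol}(x)\le\mathrm{vol}(\mathcal F)\,|\{\gamma:\gamma K\cap K\ne\emptyset\}|<\infty .$$

So some set of finite left Haar measure meets every coset in $\Gamma\backslash\mathcal G$. Hence $\Gamma$ has a fundamental domain in $\mathcal G$ of finite positive measure. Its right translates are also fundamental domains, so they have the same measure. Thus $\mathcal G$ is unimodular.

### $\Omega$ is symmetric

We follow Vey [Ve]. By [KMO], the algebra $\mathfrak a=\operatorname{Lie}\mathcal G$ consists of polynomial vector fields. It is the sum of the eigenspaces $\mathfrak a_\lambda$, for $\lambda\in\{0,\pm\frac12,\pm1\}$, of the adjoint action of $\frac12z\partial_z+w\partial_w$. Moreover $\mathfrak a_{-1}=\{u\partial_w:u\in\mathbb R^k\}$, and $\mathfrak a_{-1}\oplus\mathfrak a_{-1/2}$ is the algebra of Heisenberg translations. Unimodularity says that this adjoint action has trace zero, so
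$$\dim\mathfrak a_1+\tfrac12\dim\mathfrak a_{1/2}=k+m. \tag{6.1}$$

Fix any point $a=(0,iv)\in\Omega$. A nonzero element of $\mathfrak a_{1/2}$ or $\mathfrak a_1$ is ad-nilpotent and not central. So it does not lie in the Lie algebra of the compact stabilizer of $a$. Hence evaluation at $a$ is injective on both spaces.

By weight, $\mathfrak a_{1/2}$ evaluates into $\mathbb C^m\times0$. Along $z=0$, an element $X\in\mathfrak a_1$ has the form $q(w,w)\partial_w$ with $q$ symmetric and bilinear. The map $q$ is real on real vectors, because $[\mathfrak a_{-1},[\mathfrak a_{-1},X]]\subset\mathfrak a_{-1}$. So $X(a)=(0,-q(v,v))$ lies in $0\times\mathbb R^k$.

Thus $\dim\mathfrak a_{1/2}\le2m$ and $\dim\mathfrak a_1\le k$, and (6.1) forces equality. Therefore the vectors $[v\partial_w,X](a)=(0,2iq(v,v))$ fill $0\times i\mathbb R^k$. Together with the Heisenberg fields they span the tangent space at $a$.

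Every orbit of $\mathcal G^0$ contains a point of the form $a$. So every orbit is open, and $\mathcal G^0$ is transitive. By Hano's theorem [Ha], a bounded domain with a transitive connected unimodular Lie group of automorphisms is symmetric. This proves Theorem B. ∎
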